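\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Tp}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\bt}{\bar\theta}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf 1}

\title[Porous media equation]{Lack of uniqueness for the incompressible
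porous media equation in every H\"older class below Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the unforced incompressible 2-D porous media equation has a
continuum of solutions with the same initial density which belong to $C^\alpha$
for every $\alpha<1$ and conserve all $L^p$ norms. Their modulus of continuity
is $r|\log r|^\kappa$ for an absolute constant $\kappa$, and such initial
densities approximate any smooth one. Uniqueness holds for $\kappa=1$.
\end{abstract}

\maketitle

\section{Introduction}

In the incompressible porous media equation (IPM) a density $\rho(x,t)$ is carried
by the velocity that it generates through Darcy's law:
\begin{equation}\label{IPM}
\rho_t+\nabla\cdot(\rho v)=0,\qquad \nabla\cdot v=0,\qquad v=-\nabla P-(0,\rho).
\end{equation}
We work on $\Tp^2=\R^2/(2\pi\mathbb Z)^2$. For densities of mean zero the last two
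equations say that $v=\V\rho$, where $\V$ is the Fourier multiplier
$$
m(\xi)=\frac{(\xi_1\xi_2,-\xi_1^2)}{|\xi|^2},\qquad m(0)=0 .
$$
A bounded $\rho$ of mean zero is a weak solution with datum $\rho_0$ if, for all
$\varphi\in C_c^\infty(\Tp^2\times[0,T))$,
$$
\int_0^T\!\!\int_{\Tp^2}\rho\,(\varphi_t+\V\rho\cdot\nabla\varphi)\,dx\,dt
+\int_{\Tp^2}\rho_0\,\varphi(x,0)\,dx=0 .
$$

The equation is locally well posed in $H^s$, $s>2$ \cite{CGO}. C\'ordoba, Faraco
and Gancedo \cite{CFG} showed by convex integration that uniqueness fails in
$L^\infty$; see also \cite{Shv,Sz}. Isett and Vicol \cite{IV} raised the
regularity to $C^\alpha$, $\alpha<1/9$. Zhao \cite{Zhao}, using the scheme of Giri
and Radu \cite{GR}, reached every $\alpha<1/3$ (the case of even multipliers, which
contains IPM, is sketched in his appendix). These solutions do not conserve the
$L^2$ norm, so they cannot be made more regular than the Onsager exponent $1/3$.
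The known uniqueness theorems, on the other hand, require a velocity with an
Osgood modulus of continuity \cite{AB,IKKL}. To our knowledge the whole range
$1/3\le\alpha<1$ was open.

Here we settle that range. Let $LL^\kappa$ be the space with norm
$$
\|f\|_{LL^\kappa}=\sup|f|+\sup_{x\ne x'}
\frac{|f(x)-f(x')|}{|x-x'|\log^\kappa(e+|x-x'|^{-1})}.
$$
It is contained in $C^\alpha$ for all $\alpha<1$. We prove (Theorem \ref{main})
that, for an absolute constant $\kappa$, there are data, arbitrarily close in
$LL^\kappa$ to any smooth density, which give rise to a continuum of weak solutions with
$$
\rho,\ v\in L^\infty(0,T;LL^\kappa).
$$
Each of them is a uniform limit of classical solutions. Since uniqueness holds in
$LL^1$ (Proposition \ref{uniq}), the result is sharp in the H\"older scale, and
only the power of the logarithm can be improved. We do not determine the best power.

We do not use convex integration. The datum contains infinitely many thin layers,
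and a discrepancy travels from each layer to the next larger one. Cascades of this
kind were used by Palasek for a dyadic model \cite{Pal}, and by Hou, Qin, Song and
Zhang \cite{H1,H2} and Choi \cite{Choi} for the unforced Euler and Navier--Stokes
equations. In particular, transfer through a quadratic quantity of definite sign
and shooting from the smallest scale both appear in \cite{H2}. For IPM, cascades
of layers running towards small scales produce blow-up \cite{CMZ,Dai,Zheng}. Zheng
\cite{Zheng} uses, as we do, a profile whose derivative is large with only one
sign, together with an energy estimate for the particle displacement.

The difficulty in our problem is that nothing dissipates. A layer has to be
violently unstable at first, and then has to survive, with a huge gradient, for a
time of order one. We achieve this by letting an ambient flow turn each layer
through the vertical, from the Rayleigh--Taylor unstable side to the stable one.
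Such changes of regime are known for the Muskat problem \cite{CGZ}. The layers are
analysed by means of Kato's positive commutator for the hyperbolic tangent
\cite{Kato,HK}, which gives a quantitative form of the stability of vertical layers
(compare \cite{Gill}). The passage from linear to nonlinear instability follows the
idea of Guo and Strauss \cite{GS}.

Section 2 describes the plan and fixes the notation. Section 3 contains the linear
theory of one layer. In Section 4 we show how a layer emits and receives a signal,
and we assemble finite chains of layers. Section 5 contains the proof of the
theorem and some comments on its optimality.

\section{General strategy and notation}

A layer of thickness $h$ has density gradient of size $A$, and makes initially a
small angle $b$ with the vertical, with the heavy fluid on top.

\textbf{Reference solution:} Each layer becomes vertical at a time $t^*\approx b$.
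From that time the equation is stable both forwards and backwards, up to powers of
$A$. Prescribing each layer at its own time $t^*$ we obtain an exact solution.

\textbf{Emission:} If a layer is noticeably disturbed, then by the time $b^{1/2}$
its first moment has shifted in a fixed direction, by an amount quadratic in the
disturbance. From afar this looks like a dipole which is switched on.

\textbf{Amplification:} That dipole sits beside the next larger layer, which is
still unstable. It amplifies the signal by a factor $\exp(cb^{-2})$, with $b$ its
own angle, and this outweighs the ratio of the scales.

\textbf{Shooting:} We slide the smallest layer until some layer is noticeably
disturbed. By the two previous steps this can only be the largest one.

\medskip
The rescaled coordinates along and across a layer are $X=(s,y)\in\R^2$, with basis
$e_s,e_y$ and dual variables $\xi=(k,\eta)$. Components are written as
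superscripts. We denote by $\|\cdot\|$ and $\|\cdot\|_j$ the norms of $L^2$ and
$H^j$, and by $\langle\cdot,\cdot\rangle$ the $L^2$ product. We put
$$
\phi=\operatorname{sech}y,\qquad \zeta=\tanh y,\qquad d\zeta=\phi^2dy,\qquad
a=\min(|k|,1).
$$
The parameters of a layer are
$$
b\ll1,\qquad A=b^{-p},\qquad \delta=A^{-q},\qquad R=\delta^{-16}.
$$
In $A^C$ and $b^{\pm C}$ the exponent $C$ is an absolute constant, independent of
$p$ and $q$, which may change from line to line. We take $p$ large, then $q$ large,
and finally $b$ small. The constants in $\lesssim$ and $O(\cdot)$ may depend on
$p,q$ and on the ambient flow of Section \ref{geom}, but not on $b$ or on the
number of layers. An $O(\cdot)$ term in an equation between functions is measured in
$L^2$ unless stated otherwise.

Fix smooth $\gamma,\chi_1:\R\to[0,1]$, with $\gamma=0$ on $(-\infty,-\frac12]$,
$\gamma=1$ on $[-\frac14,\infty)$, $\chi_1=1$ on $[-\frac12,\frac12]$ and
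$\chi_1=0$ outside $[-1,1]$. The model profile is
$$
\bt=\chi(s)^2F(y),\qquad \chi(s)=\chi_1(s/R),\qquad
F(y)=(1+\tanh y)\,\gamma(by)\,\gamma(-y/A).
$$
Thus $F'=\phi^2+r$, where $r$ and its derivatives are $O(1/A)$ uniformly and
$\int r^2dy\lesssim1/A$. For $y\le A/4$ we have $|F-1-\zeta|\lesssim e^{-1/(2b)}$.
We also set
$$
Q=[-2R,2R]\times[-\tfrac3{4b},A],\qquad X_*=(0,-1/b)\notin Q .
$$

If $S(k)$ is a bounded family of operators on $L^2(dy)$ which is
$\frac12$-H\"older in $k$, then writing $\chi_1$ as a Fourier integral gives
\begin{equation}\label{slow}
\|[S(D_s),\chi_1(s/\ell)]\|\lesssim \ell^{-1/2}.
\end{equation}
We use freely the standard consequences of the energy method for \eqref{IPM} and
for \eqref{prof} below: local existence and uniqueness in $H^3$, continuous
dependence in $H^3$, and continuation while the $H^3$ norm is bounded.

\section{Porous media equation near a layer}

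\subsection{Moving coordinates}

Let $x=x_0(t)+hG(t)X$ with $|\det G|=1$, and let $\rho=Ah\,\theta(X,t)$. In these
coordinates the velocity induced by $\rho$ in the plane is $A\V_G\theta$, where
$\V_G$ has symbol
$$
m_G(\xi)=G^{-1}m(G^{-T}\xi)=-g+\frac{g\cdot\xi}{\xi\cdot\Gamma\xi}\,\Gamma\xi,
\qquad g=G^{-1}(0,1),\quad \Gamma=G^{-1}G^{-T}.
$$
Define $c,\beta$ by $g=ce_s+\beta\Gamma e_y$. Then $m_G(e_y)=-ce_s$ and
$\beta=g^y/\Gamma^{yy}$. We write $\V_G=-ce_s+\K_G$. For $G$ near the matrix $G_0$ below,
the symbol of $\K_G$ is real, even and $O(|k|/|\xi|)$. We are led to
\begin{equation}\label{prof}
\theta_t+(A\V_G\theta+e)\cdot\nabla\theta=0 ,
\end{equation}
where $e$ collects the remaining velocity. Let $G_b$ be the orthogonal matrix with
columns $(-b,1)/\sqrt{1+b^2}$ and $(1,b)/\sqrt{1+b^2}$. Constants $C_*\ge1$ and
$T\le10^{-3}/C_*$ will be fixed in Section \ref{geom}.

\begin{Def}\label{deflayer}
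A pair $(G,e)$ is \emph{admissible} if $G\in C^1([0,T])$, $e\in C([0,T];H^3)$ and
$$
G(0)=G_b,\quad|\det G|=1,\quad |\dot G|\le C_*,\quad -2\le\dot g^y\le-\tfrac12,
\quad \|e\|_3\le R^{-1},
$$
with $\dv e=0$ on $Q$. A \emph{layer} is a solution $\theta\in C([0,T];H^3)$ of
\eqref{prof}, with $(G,e)$ admissible, which is supported in $Q$ and such that
$w=\theta-\bt$ satisfies
$$
\|w(0)\|_3\le\delta^2,\qquad \mu(\theta):=\sup_{[0,T]}\|w\|_3\le\delta .
$$
\end{Def}

For an admissible pair, $\frac12\le c\le2$, and $\beta$ changes from positive to
negative at a unique time $t^*\le2b$. Moreover
\begin{equation}\label{beta}
\beta\le2b,\qquad |\beta(t)|\ge\tfrac14|t-t^*| .
\end{equation}
Put $U=A\V_G\bt=-Ac\bt e_s+v_0$ and $E=U\cdot\nabla\bt$. The symbol of $\K_G$ is
$O(|k|/|\xi|)$, hence also $O(|k/\eta|^{3/4})$, and
$|\widehat F(\eta)|\lesssim A\langle\eta\rangle^{-2}$. Therefore
\begin{equation}\label{res}
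\|v_0\|_{L^\infty}\le A^CR^{-3/4},\qquad \|\nabla v_0\|_3\le A^CR^{-1/2},\qquad
\|E\|_3\le A^CR^{-1/4}=A^C\delta^4 .
\end{equation}
With $\Lc w=w_t+U\cdot\nabla w+A\V_Gw\cdot\nabla\bt$, equation \eqref{prof} becomes
\begin{equation}\label{weq}
\Lc w+(A\V_Gw+e)\cdot\nabla w=-E-e\cdot\nabla\bt .
\end{equation}

\subsection{Linear estimates}

We first show that high frequencies grow at most polynomially, whatever the sign
of $\beta$.

\begin{lemma}\label{HF}
There is an absolute constant $C_1$ with the following property. Let $j\in\{1,3\}$,
let $J\subset[0,T]$ be an interval containing $t_0$, and let $w\in C(J;H^j)$ solve
$\Lc w+v\cdot\nabla w=f$ with $\sup_J\|v\|_3\le A^{-C_1}$. Then
$$
\sup_J\|w\|_j\le A^{C}\Big(\|w(t_0)\|_j+\sup_J\|w\|+\sup_J\|f\|_j\Big).
$$
\end{lemma}

\begin{proof}
Let $\psi(\varrho)=\chi_1(\varrho/A^2)\operatorname{arsinh}\varrho$, so that
$|\psi|\le3\log A$, $|\psi'|\le2$ and $\psi'\ge\langle\varrho\rangle^{-1}-1/A$. For
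$t\ge t_0$ we use a smooth positive even symbol $\Psi$ which, for $|\xi|\ge1$, equals
$$
\Psi(\xi)=(k^2+\eta^2/A^2)^{j/2}\,e^{-C_2\psi(\eta/k)} .
$$
Here $C_2$ is an absolute constant such that
$|m_G^y|\le\frac12C_2\langle\eta/k\rangle^{-1}$. We have
$\Psi\ge A^{-C}\langle\xi\rangle^j$, and each seminorm of $\Psi$ as a symbol of
order $j$ is at most $A^C$.

Apply $\Psi(D)$ to the equation. From
$|\Psi(\xi)-\Psi(\xi')|\le A^C|\xi-\xi'|(\langle\xi'\rangle^{j-1}+|\xi-\xi'|^{j-1})$
and Young's inequality,
$$
\|[\Psi,(v_0+v)\cdot\nabla]w\|\le A^C\|\nabla(v_0+v)\|_2\|w\|_j\le\|\Psi w\|
$$
if $C_1$ is large. The field $U+v$ has bounded divergence, and the terms containing
$\partial_s\bt$ have size $A^CR^{-1}\|w\|_j$. By the symbolic calculus, what
remains on the right of the equation for $\Psi w$ is, up to an error
$A^C\|w\|_{j-1}$, the operator with real symbol
$$
A\,\partial_y\bt\,\big(c\,k\partial_\eta\log\Psi-m_G^y\big)
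=A\,\partial_y\bt\,\big(-cC_2\psi'(\eta/k)-m_G^y+O(1/A)\big)\qquad(|\xi|\ge1)
$$
acting on $\Psi w$. The bracket is bounded, and is bounded above by $O(1/A)$. The
same is true of $-\partial_y\bt$. So the symbol is bounded above by a constant, and
the sharp G\aa rding inequality \cite[Theorem 18.1.14]{Hor} gives
$$
\frac d{dt}\|\Psi w\|^2\lesssim\|\Psi w\|^2+A^C\|w\|_{j-1/2}^2+A^C\|f\|_j^2
\lesssim\|\Psi w\|^2+A^C\big(\|w\|^2+\|f\|_j^2\big),
$$
by interpolation. Now use Gronwall's lemma. For $t\le t_0$ replace $C_2$ by $-C_2$.
\end{proof}

For the $L^2$ norm we use the displacement. Given $w$ with $\Lc w=f$, define $z$
and $w_2$ by
\begin{equation}\label{zdef}
z_t+U\cdot\nabla z-z\cdot\nabla U=A\V_Gw,\quad z(t_0)=0,\qquad
w=-z\cdot\nabla\bt+w_2 .
\end{equation}
Then $\dv z=0$ and $(\partial_t+U\cdot\nabla)w_2=f+z\cdot\nabla E$. In the variables
$(s/A,y)$ the field $U$ has bounded first and second derivatives. Hence, on any
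interval containing $t_0$,
\begin{equation}\label{zbound}
\|z\|_j\le A^C\sup\|w\|_j\quad(j=0,1),\qquad
\|w_2\|\le\|w(t_0)\|+\sup\|f\|+A^C\delta^4\sup\|w\| .
\end{equation}
Now $A\V_Gw=-Agw-\Gamma\nabla P$ for some $P$, and
$z\cdot\nabla U=-Ac(z\cdot\nabla\bt)e_s+z\cdot\nabla v_0$. Since
$g-ce_s=\beta\Gamma e_y$, we get
\begin{equation}\label{zeq}
z_t+U\cdot\nabla z+\Gamma\nabla P=A\beta\chi^2F'z^y\,\Gamma e_y
+O\big(A\|w_2\|+\delta^2\|z\|\big).
\end{equation}
Let $\langle z,z'\rangle_G=\langle Gz,Gz'\rangle$. In this product $\Gamma\nabla P$
is orthogonal to $z$, and therefore
\begin{equation}\label{zen}
\frac d{dt}\|z\|_G^2=2A\beta\|\chi\phi z^y\|^2+O\big(\|z\|^2+A\|w_2\|\|z\|\big).
\end{equation}

\begin{Prop}\label{ref}
If $(G,e)$ is admissible, the solution of \eqref{prof} with $\theta(t^*)=\bt$ is a
layer, and $\mu(\theta)\le\delta^3$.
\end{Prop}

\begin{proof}
Consider an interval around $t^*$ on which $\mu:=\sup\|w\|_3\le\delta$. By
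\eqref{weq}, $\|\Lc w\|\le A^C(\delta^4+\delta\mu)$. Take $t_0=t^*$ in
\eqref{zdef}. Since $\beta\,(t-t^*)\le0$, \eqref{zen} gives
$\|z\|\lesssim A\sup\|w_2\|$ on both sides of $t^*$. By \eqref{zbound},
$\|w\|\le A^C(\delta^4+\delta\mu)$, and Lemma \ref{HF} gives the same bound for
$\mu$. Thus $\mu\le\delta^3$, and the solution extends to $[0,T]$. Finally the
velocity is uniformly $-Ac\bt e_s+O(A^C\delta)$. So particles move by $O(A)$ in $s$
and by $o(1)$ in $y$, and the support stays well inside $Q$.
\end{proof}

\subsection{A positive commutator}

In this subsection and the next, $k$ is fixed and functions depend only on $y$, so
that $\nabla=(ik,\partial_y)$. Let $\Lambda=1+|k|$, and let $M_k$ be the convolution with
$$
\mathrm{p.v.}\ i\sgn(k)\,\frac{e^{-\Lambda|y|}}{\sinh y}.
$$
Its symbol is real and uniformly bounded, and the symbol of $aM_k$ is Lipschitz in
$k$ uniformly in $\eta$. The kernel of $\phi M_k\phi^{-1}-M_k$ is bounded by
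$2e^{-\Lambda|y-y'|}$. The kernel of $[M_k,f]$ is bounded by
$\|f'\|_{L^\infty}e^{-\Lambda|y-y'|}$. Hence
\begin{equation}\label{M}
\|\phi M_kh\|\lesssim\|\phi h\|,\qquad \|k[M_k,f]\|\lesssim\|f'\|_{L^\infty}.
\end{equation}
Kato's identity $\tanh y-\tanh y'=\sinh(y-y')\phi(y)\phi(y')$ shows that
$$
\Bc_k:=ik[M_k,\zeta]\quad\text{has kernel}\quad |k|\,\phi(y)e^{-\Lambda|y-y'|}\phi(y').
$$
We write $Y^\perp$ for the component of $Y$ orthogonal to $\phi$ in $L^2(dy)$.

\begin{lemma}\label{coer}
For every vector field $h$, with $Y=\phi h^y$,
$$
\|Y^\perp\|^2+a^2\|Y\|^2\lesssim a\langle\Bc_kh,h\rangle+\|\dv h\|^2 .
$$
\end{lemma}

\begin{proof}
Let $|f|_\Lambda=\|(\Lambda^2-\partial_y^2)^{-1/2}f\|$. Then
$a\langle\Bc_kh,h\rangle=2a|k|\Lambda|\phi h|_\Lambda^2\ge k^2|\phi h|_\Lambda^2$.
Since $Y'+\zeta Y=-ik\phi h^s+\phi\dv h$, the right-hand side of the lemma controls
$|Y'+\zeta Y|_\Lambda^2+k^2|Y|_\Lambda^2$. If $|k|\ge10$ we conclude from
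$\|Y\|^2=|Y'|_\Lambda^2+\Lambda^2|Y|_\Lambda^2$ and
$|\zeta Y|_\Lambda\le\|Y\|/\Lambda$. If $|k|\le10$, then $|\cdot|_\Lambda$ is
equivalent to the $H^{-1}$ norm. Because $\zeta^2+\zeta'=1$, the operator
$-\partial_y+\zeta$ is an isometry of $H^1$ onto $\{\phi\}^\perp$. By duality,
$\|Y^\perp\|=\|Y'+\zeta Y\|_{H^{-1}}$. Finally
$\|Y\|\lesssim\|Y^\perp\|+\|Y\|_{H^{-1}}$.
\end{proof}

\subsection{The frozen layer}

At time zero $\V_G^y=-c(0)H$, where $H$ has symbol $(bk^2-k\eta)/|\xi|^2$. For
$k>0$, $H_k$ is the convolution with $\frac k2(b-i\sgn y)e^{-k|y|}$. It follows that
$\|\phi^2H_k\|\lesssim a^{1/2}$ and $\|\partial_k\phi^2H_k\|\lesssim a^{1/2}/|k|$.
In particular $\phi^2H_k$ is $\frac12$-H\"older in $k$. The linearization about an
infinite straight layer is
$$
L=(1+\zeta)\partial_s+\phi^2H,\qquad L_k=ik(1+\zeta)+\phi^2H_k .
$$

\begin{lemma}\label{spec}
For small $b$ there are $k_0\in[b/8,b]$ and $\lambda_0\in\mathbb C$, with
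$|\lambda_0|\le1$ and $\omega:=\re\lambda_0\ge b^2/7$, such that:
\begin{itemize}
\item[a)] $\|e^{\tau L_k}\|\le b^{-C}e^{\omega\tau}$ for all $k$ and $0\le\tau\le b^{-4}$.
\item[b)] If $h_0$ is bounded, $h_0(0)=1$ and $|h_0'|\lesssim b$, then the distance
from $\phi^2h_0$ to the range of $\lambda_0-L_{k_0}$ is at least $b^C$.
\end{itemize}
\end{lemma}

\begin{proof}
By conjugation we may assume $k\ge0$. Let $V=\lambda-ik(1+\zeta)$. We estimate the
solutions of $(\lambda-L_k)w=f$ for $\re\lambda\ge b^2/7$. If $k\le b^5$, then
$\|\phi^2H_k\|\ll b^2$, and so $\|w\|\le b^{-C}\|f\|$.

\emph{Short waves.} Let $N=c(0)^{-1}\V_{G_b}w=-(1,b)w-\nabla P$, and put
$z^y=N^y/V$ and $z^s=(N^s-\phi^2z^y)/V$. A direct computation gives $\dv z=0$,
$w=-\phi^2z^y+f/V$ and
$$
Vz+\nabla P=b\phi^2z^ye_y-(1,b)f/V .
$$
Test this with $z$ and with $M_kz$, which are both divergence free, and take real
parts. With $Y=\phi z^y$, \eqref{M} yields
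$$
\re\lambda\,\|z\|^2+\langle\Bc_kz,z\rangle\lesssim b\|Y\|^2+\|f/V\|\|z\| .
$$
By Lemma \ref{coer}, $a\|Y\|^2\lesssim\langle\Bc_kz,z\rangle$. So there is an absolute
$C_0\ge1$ such that $\|w\|\le b^{-C}\|f\|$ whenever $k\ge C_0b$.

\emph{Long waves.} Let $b^5\le k\le C_0b$ and $\lambda=ik+k\sigma$, where now we only
assume $\re\sigma\ge c_1b$, with $c_1=1/(20C_0)$. Consider the more general equation
$(\lambda-L_k)w=k\phi^2h_0+f$. Then $w=\phi^2u+f/V$, where $u=(H_kw+kh_0)/V$ solves
\begin{equation}\label{ueq}
(\sigma-i\zeta)u=\frac12\int(b-i\sgn(y-y'))e^{-k|y-y'|}u(y')\,d\zeta'+h,
\qquad h=h_0+\frac1kH_k\frac fV .
\end{equation}
Set
$$
\bar u=\tfrac12\int u\,d\zeta,\qquad |u|_*=\int\langle y\rangle|u|\,d\zeta,\qquad
[h]=\Big|\frac{h'}{\sigma-i\zeta}\Big|_* .
$$
We have $|u-\bar u|_*\lesssim|u'|_*$, and by H\"older's inequality
$\int\langle y\rangle^2|\sigma-i\zeta|^{-1}d\zeta\lesssim b^{-1/10}$. When we
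differentiate \eqref{ueq} in $y$, the terms $-i\phi^2u$ on both sides cancel and leave
\begin{equation}\label{uder}
(\sigma-i\zeta)u'=\frac k2\int(i-b\sgn(y-y'))e^{-k|y-y'|}u(y')\,d\zeta'+h' .
\end{equation}
The right-hand side is, pointwise, $ik\bar u+h'+O(b^2\langle y\rangle|u|_*)$. By the
contraction principle, \eqref{uder} determines $u$ from $\bar u$ and $h'$, linearly,
and analytically in $\sigma$ when $h'=0$. Moreover
\begin{equation}\label{uosc}
|u-\bar u|_*\lesssim b^{9/10}|\bar u|+[h].
\end{equation}
Next integrate \eqref{ueq} against $d\zeta$. We use
$\int\sgn(y-y')\,d\zeta=-2\zeta(y')$ and $2\int\zeta u\,d\zeta=\int u'd\zeta$, and the
fact that the odd part of the kernel has double integral zero. This gives
$$
2(\sigma-b)\bar u-i\int u'\,d\zeta=\int h\,d\zeta+O\big(b^2|u|_*+b|u-\bar u|_*\big).
$$
Inserting \eqref{uder} and \eqref{uosc} we arrive at
\begin{equation}\label{disp}
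2\Dc_k(\sigma)\bar u=\int h\,d\zeta+O([h]),\qquad
\Dc_k(\sigma)=\sigma-b+\frac k2\int_{-1}^1\frac{d\zeta}{\sigma-i\zeta}+O(b^{19/10}),
\end{equation}
where $\Dc_k$ is analytic in $\sigma$. Thus $|\Dc_k|\ge|\sigma|/2$ for
$|\sigma|\ge b^{1/2}$, whereas
\begin{equation}\label{disp2}
\Dc_k(\sigma)=\sigma-b+\tfrac\pi2k+O(b^{3/2})\qquad\text{for }|\sigma|\le2b^{1/2}.
\end{equation}

Let $\omega_*$ be the supremum of $k\re\sigma$ over all $k\in[b^5,C_0b]$ and all zeros
of $\Dc_k$ with $\re\sigma\ge2c_1b$. Rouch\'e's theorem for $k=b/\pi$ shows that
$\omega_*\ge b^2/(2\pi)-O(b^{5/2})$. Choose such a pair $(k_0,\sigma_0)$ with
$k_0\re\sigma_0\ge\omega_*-b^4$, and put $\lambda_0=ik_0+k_0\sigma_0$. By
\eqref{disp2}, $k_0\in[b/8,b]$.

The part of $h$ which comes from $f$ contributes at most $b^{-C}\|f\|$ to
$\|h\|_{L^\infty}+[h]$. In the situation of b) we have $\int h_0\,d\zeta=2+O(b)$ and
$[h_0]\lesssim b^{9/10}$. As $\Dc_{k_0}(\sigma_0)=0$, \eqref{disp} forces
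$\|f\|\ge b^C$. This proves b).

Now let $\re\lambda\ge\omega+2b^4$. We claim that $|\Dc_k(\sigma)|\ge b^4$. If not,
then $|\sigma|\le b^{1/2}$, and $\Dc_k'=1+O(b^{1/2})$ near $\sigma$ by \eqref{disp2}
and Cauchy's estimate. So $\Dc_k$ has a zero within $2b^4$ of $\sigma$, contrary to
the definition of $\omega_*$. Taking $h_0=0$ in \eqref{disp}, \eqref{uosc} and
\eqref{ueq}, we bound in turn $|\bar u|$, $|u|_*$, $\|u\|_{L^\infty}$ and $\|w\|$ by
$b^{-C}\|f\|$.

\emph{The semigroup.} We have shown that $\|w\|\le b^{-C}\|(\lambda-L_k)w\|$ for all
$k$ in the half plane $\re\lambda\ge\omega':=\omega+2b^4$. By connectedness this half
plane lies in the resolvent set. Let $w(\tau)=e^{\tau L_k}w_0$. Since
$\re\langle L_kw,w\rangle\lesssim\|w\|^2$, we have $\|w(\tau)\|\lesssim\|w(\tau')\|$
for $0\le\tau-\tau'\le1$. Plancherel's theorem in $\tau$, applied to
$\min(\tau,1)w(\tau)$, gives
$\int_0^\infty e^{-2\omega'\tau}\|w\|^2d\tau\le b^{-C}\|w_0\|^2$. These two facts imply a).
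\end{proof}

\section{The construction}

\subsection{The dipole of a layer}

For a layer $\theta$ let
$$
D(t)=\int X\theta\,dX,\qquad
\Phi(t)=A\int_0^t\big(\langle\K_G\bt,\bt\rangle-c\|\theta(0)\|^2e_s\big)dt' .
$$
Notice that $\Phi$ depends only on $G$ and on $\|\theta(0)\|$.

\begin{Prop}\label{emit}
To every layer one can associate a number $\Nc\ge0$ such that
\begin{equation}\label{Nsize}
\Nc\le A^C\mu(\theta)^2,\qquad \mu(\theta)^2\le A^C(\Nc+\delta^3),
\end{equation}
and, for all $t\in[0,T]$,
\begin{equation}\label{step}
D(t)-D(0)-\Phi(t)=\Nc e_s+O\big((b^{1/2}+\one_{t\le b^{1/2}})\Nc+A^C\delta^3\big).
\end{equation}
\end{Prop}

\begin{proof}
Let $\Oc$ stand for any quantity bounded by $A^C\delta^3$. The norm $\|\theta\|$ is
conserved, and $\dot D=\int\theta(A\V_G\theta+e)$. By \eqref{res} the terms
$2\int v_0w$ and $\int e\theta$ are $\Oc$. Hence
\begin{equation}\label{Ddot}
\dot D=\dot\Phi+A\langle\K_Gw,w\rangle+\Oc .
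\end{equation}
Define $z$ by \eqref{zdef} with $t_0=0$. By \eqref{weq} and \eqref{zbound},
$\|z\|_1\le A^C\mu(\theta)$ and $\|w_2\|\le A^C\delta^2$. Regard $a$ as a multiplier in
$s$, and put
$$
Z=\chi z,\qquad h=\chi^2z,\qquad Y=\phi h^y,\qquad
n(t)=A\|a^{1/2}Y\|^2,\qquad \Nc=\int_0^Tn\,dt .
$$
The first inequality in \eqref{Nsize} is clear. Note that $\|\dv h\|\lesssim\|z\|/R$.

\emph{Two weighted estimates.} By \eqref{zeq},
$$
Z_t-Ac\chi^2F\partial_sZ+\chi\Gamma\nabla P=A\beta\chi^2F'Z^y\Gamma e_y+O(A^C\delta^2).
$$
Test this with $SZ$, where $S=a$ or $S=aM_k$. By \eqref{slow} we may commute $\chi$
with $S$ and with $a^{1/2}$ at the cost of $\Oc$. The pressure term
$\langle\nabla P,\chi S\chi z\rangle$ is also $\Oc$. Indeed, if $\mathbb Q$ is the
projection onto gradients, then the symbol of $\mathbb QS$ is Lipschitz in $k$
uniformly in $\eta$. So, up to $\Oc$, we may replace $\mathbb Q\chi S\chi z$ by
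$\chi^2\mathbb QSz=0$. Writing $\mathcal E=\|a^{1/2}Z\|_G^2$ and using $r=O(1/A)$, we obtain
$$
\frac d{dt}\langle Z,SZ\rangle_G=Ac\langle[S,F\partial_s]h,h\rangle_G
+2A\beta\langle\phi^2h^y,Sh^y\rangle+O(\mathcal E)+\Oc .
$$
For $S=a$ this reads $\dot{\mathcal E}=2\beta n+O(\mathcal E)+\Oc$. Since
$\beta\le4b-|\beta|$, Gronwall's lemma gives
\begin{equation}\label{w1}
\sup\mathcal E+\int_0^T|\beta|n\,dt\lesssim b\Nc+\Oc .
\end{equation}
For $S=aM_k$, \eqref{M} shows that $[S,F\partial_s]=a(\Bc_k+O(1/A))$ and that the
second term is $O(|\beta|n)$. Integrating in time and using Lemma \ref{coer} and
\eqref{w1}, we find
\begin{equation}\label{w2}
\int_0^T\mathcal R\,dt\lesssim b\Nc+\Oc,\qquad
\mathcal R:=A\|Y^\perp\|^2+A\|aY\|^2+\|a^{1/2}h\|^2 .
\end{equation}

\emph{The quadratic form.} The symbol of $\K_G$ is a rational function of $\eta/k$.
It vanishes at infinity and has two simple poles near $\pm i$. So at frequency $k$ the
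operator $\K_G$ is a convolution whose kernel is pointwise
$$
\tfrac12|k|e^{-|k||y|}\big(1,i\sgn(ky)\big)+O\big((b+t)|k|e^{-|k||y|/2}\big),
$$
the first term being the kernel for $G=G_0$. The function $|k|e^{-|k||y|/2}$ is positive
definite. By the Cauchy--Schwarz inequality, at frequency $k$,
$$
|\langle\K_Gf_1,f_2\rangle|\lesssim N(f_1)N(f_2),\qquad
N(f)^2=\min\big(|k|\|f\|_{L^1}^2,\|f\|^2\big),
$$
and the error kernel satisfies the same bound with a factor $b+t$. Now
$w=-\phi Y-rh^y+O(A^C\delta^2)$. At each frequency,
$$
N(\phi Y)^2\lesssim a\|Y\|^2,\qquad N(\phi Y^\perp)^2\lesssim a\|Y^\perp\|^2,\qquad
N(rh^y)^2\lesssim a\|h\|^2/A .
$$
If $Y$ is a multiple of $\phi$, the odd part of the kernel drops out, and
$\int\phi^2=2$ gives $\langle\K_{G_0}\phi Y,\phi Y\rangle=a\|Y\|^2(e_s+O(a))$.
Integrating in $k$,
$$
A\langle\K_Gw,w\rangle=ne_s+O\big((b+t)n+\mathcal R+(n\mathcal R)^{1/2}\big)+\Oc .
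$$
By \eqref{beta}, \eqref{w1} and \eqref{w2}, the time integral of the error is
$O(b^{1/2}\Nc)+\Oc$. Likewise $\int_t^Tn\lesssim b^{1/2}\Nc+\Oc$ for $t\ge b^{1/2}$.
Together with \eqref{Ddot} this proves \eqref{step}.

\emph{The lower bound.} At frequency $k$ we have
$\|Y\|^2\lesssim\|h^y\|\|\partial_yh^y\|\le|k|\|h\|^2+\|h\|\|\dv h\|$. So the
frequencies $|k|\le A^{-2}$ contribute $O(A^{-2}\|z\|^2)$ to the full norm $\|Y\|^2$, and
the others contribute at most $An$. Since $\chi^2\le A^{-1}+A\chi^4$,
$$
A\|\chi\phi z^y\|^2\le\|z\|^2+A^2\|Y\|^2\lesssim\|z\|^2+A^3n .
$$
By \eqref{zen}, $\|z\|^2$ and hence $\|w\|^2$ are at most $A^C(\Nc+\delta^4)$. Lemma
\ref{HF} gives the second inequality in \eqref{Nsize}.
\end{proof}

\subsection{The response to a dipole}

Let $K_G$ be the kernel of $\V_G$ away from the origin. For a unit vector $d\in\R^2$,
the field of a dipole placed at $X_*$ is
$$
\Theta(X)=-d\cdot\nabla K_{G_b}(X-X_*),\qquad \|\Theta\|_{H^1(Q)}\lesssim1 .
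$$
The next result says that two layers cannot both persist if their environments differ
by even a very weak dipole.

\begin{Prop}\label{amp}
Let $\theta,\tilde\theta$ be layers with the same initial value, corresponding to $(G,e)$
and $(\tilde G,\tilde e)$. Let $\W(t)=\sup_{[0,t]}\|\tilde\theta-\theta\|$. Assume that,
for some $\nu>0$ and all $t\le t_1:=2b^{-4}/A$,
\begin{equation}\label{hyp}
\begin{aligned}
|\tilde G-G|&\le R^{-1}(\W+\nu),\\
\|\tilde e-e-\nu\Theta\|_{H^1(Q)}&\lesssim R^{-1}\W+\nu\big(A^{-1/2}+\one_{t\le A^{-2}}\big).
\end{aligned}
\end{equation}
Then $\nu<e^{-5/b}$.
\end{Prop}

\begin{proof}
The difference $W=\tilde\theta-\theta$ satisfies $W(0)=0$ and
$$
\Lc W+(A\V_G\tilde w+e)\cdot\nabla W=-A\V_GW\cdot\nabla w
-\big(\tilde e-e+A(\V_{\tilde G}-\V_G)\tilde\theta\big)\cdot\nabla\tilde\theta .
$$
The first term on the right is $O(A\delta\|W\|_1)$ in $H^1$. Also
$\|\tilde\theta\|_1\lesssim(AR)^{1/2}$. So Lemma \ref{HF} with $j=1$ gives
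\begin{equation}\label{H1}
\|W(t)\|_1\le A^C(\W(t)+\nu).
\end{equation}

\emph{Freezing the coefficients.} We use the time $\tau=A\int_0^tc$, in the range
$0\le\tau\le\tau_*:=b^{-4}$, where $t\le t_1\le A^{-1/2}$. Put $\nu'=\nu/A$ and
$\Sigma=-c(0)^{-1}\phi^2\gamma(by)\Theta^y$. We have $c^{-1}\V_G^y=-H+O(t)$ and
$F'=\phi^2+O(1/A)$. By \eqref{H1} and \eqref{res}, the terms which contain $w$,
$\tilde w$, $e$, $v_0$ or $\partial_s\bt$ are negligible. Hence
$$
W_\tau=\chi^2(F\partial_s+\phi^2H)W+\nu'\Sigma
+O\big(A^{-1/2}(\W+\nu')+\nu'\one_{\tau\le2/A}\big).
$$
In the region $y>A/4$ this is a transport equation in $s$ with a small source. So the
$L^2$ norm of $W$ there is $O(\tau_*A^{-1/2}(\W+\nu'))$. Therefore
$W^\flat=W\one_{y\le A/4}$ satisfies $\W\lesssim\nu'+\sup_{[0,\tau]}\|W^\flat\|$ and
$$
W^\flat_\tau=\chi^2LW^\flat+\nu'\Sigma+O(\mathcal F),\qquad
\mathcal F:=A^{-1/3}(\W+\nu')+\nu'\one_{\tau\le2/A}.
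$$
For $s_0\in\R$ let $\vartheta_{s_0}=\chi_1((s-s_0)/R^{1/2})$ and
$W_{s_0}=\vartheta_{s_0}W^\flat$. Then
\begin{equation}\label{loc}
\partial_\tau W_{s_0}=\chi(s_0)^2LW_{s_0}+\nu'\vartheta_{s_0}\Sigma+f_{s_0},\qquad
\|f_0\|^2+R^{-1/2}\!\int\|f_{s_0}\|^2ds_0\lesssim\mathcal F^2 .
\end{equation}
Indeed, $\chi^2-\chi(s_0)^2=O(R^{-1/2})$ on the support of $\vartheta_{s_0}$, and this
error is controlled by \eqref{H1}. The commutator $[L,\vartheta_{s_0}]W^\flat$ is
$O(R^{-1/4}\|W\|)$ for $s_0=0$, by \eqref{slow}. By Plancherel's theorem in $s_0$ and the
H\"older continuity of $\phi^2H_k$, the same bound holds in mean square with respect
to $R^{-1/2}ds_0$.

\emph{Upper bound.} Apply Duhamel's formula and Lemma \ref{spec} a) to \eqref{loc},
recalling that $0\le\chi\le1$, and take the mean square in $s_0$. We get
$$
\W(\tau)\lesssim\nu'+b^{-C}\int_0^\tau e^{\omega(\tau-\tau')}
\big(\nu'+A^{-1/3}\W(\tau')\big)d\tau' .
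$$
For $p$ large it follows that $\W(\tau)\le b^{-C}\nu'e^{\omega\tau}$.

\emph{Lower bound.} Suppose that $\nu\ge e^{-5/b}$, and let
$\Xi=\int_0^{\tau_*}e^{-\lambda_0\tau}W_0\,d\tau$. By the upper bound,
$\|\Xi\|\le b^{-C}\nu'$ and
$\int_0^{\tau_*}e^{-\omega\tau}\mathcal F\,d\tau\le b^{-C}A^{-1/3}\nu'$. Since $\theta$ and
$\tilde\theta$ are layers, $\|W\|\le2\delta$. Moreover
$e^{-\omega\tau_*}\le e^{-1/(7b^2)}\ll\nu'/A$. So the boundary term at $\tau_*$ is
negligible, and \eqref{loc} with $s_0=0$ gives
\begin{equation}\label{lap}
(\lambda_0-L)\Xi=\lambda_0^{-1}\nu'\Sigma+O(b^{-C}A^{-1/3}\nu').
\end{equation}
Take the Fourier transform in $s$, and restrict to $k\in I=[k_0,k_0+A^{-1/3}]$. From the
kernel of $H_k$,
$$
\widehat\Sigma(k)=c_k\,\phi^2\gamma(by)e^{-ky},\qquad
|c_k|\approx k^2e^{-k/b}|id^s-d^y|\approx b^2 .
$$
By Lemma \ref{spec} b), $\widehat\Sigma(k)$ is at distance at least $b^C$ from the range
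of $\lambda_0-L_{k_0}$. Also $\|L_k-L_{k_0}\|\lesssim A^{-1/3}/b$ on $I$. Taking the
$L^2(I)$ norm in \eqref{lap} we obtain $b^CA^{-1/6}\le b^{-C}A^{-1/3}$. This is false for
$p$ large.
\end{proof}

\subsection{Geometric setup}\label{geom}

From now on $p$ and $q$ are fixed. The operator $\V$ ignores constants, so we drop the
condition of mean zero until the end of the proof. Let $\rho_*$ be a smooth solution of
$\rho_t+\V\rho\cdot\nabla\rho=0$, with velocity $v_*$, such that
\begin{equation}\label{base}
\rho_*(\cdot,0)=0\ \text{ on }B(x_*,10h_0),\qquad \partial_2v_{*,1}(x_*,0)=1,
\end{equation}
for some $x_*$ and some small $h_0>0$. Let $x_*(t)$ be the trajectory of $x_*$, and let
$\dot G_*=\nabla v_*(x_*(t))G_*$ with $G_*(0)=G_0$. Then $\dot g_*^y(0)=-1$. We fix
$C_*=2+2\sup|\nabla v_*|$. We then fix $T\le10^{-3}/C_*$ so small that
$-\frac32\le\dot g_*^y\le-\frac34$ on $[0,T]$ and that particles move less than $h_0/2$.

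Given a small $b_0$, put
$$
b_n=b_{n-1}^{4p}=A_{n-1}^{-4},\qquad h_n=e^{-1/b_{n-1}}\qquad(n\ge1).
$$
An index $n$ indicates the objects of Sections 2 and 3 for $b=b_n$. We write $\Pi_n$ for
any fixed power of $R_n/h_{n-1}$. If $b_0$ is small, then $\Pi_n\le h_n^{-1/10}$ for all
$n\ge1$.

\begin{Def}
A \emph{configuration} is a family $(\rho^0,\theta_1,\dots,\theta_N)$, continuous from
$[0,T]$ to $H^2$, such that for all $t$
$$
\|\rho^0-\rho_*\|_3\le h_1,\quad \rho^0=0\text{ on }B(x_*,8h_0),\quad
\operatorname{supp}\theta_n\subset Q_n,\quad \|\theta_n-\bt_n\|_3\le\delta_n .
$$
Its \emph{density} is $\rho=\sum_{n=0}^N\rho^n$, defined recursively by
$u_n=\V\rho^{<n}$, where $\rho^{<n}=\sum_{j<n}\rho^j$, and
\begin{equation}\label{frames}
\dot x_n=u_n(x_n),\qquad \dot G_n=\nabla u_n(x_n)G_n,\qquad
\rho^n(x_n+h_nG_nX)=A_nh_n\theta_n(X).
\end{equation}
The initial values are $G_n(0)=G_{b_n}$, $x_1(0)=x_*$ and
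$x_{n+1}(0)=x_n(0)+h_nG_{b_n}X_{*,n}$.
\end{Def}

Away from the origin, $\V$ has a smooth kernel $K$. On the fundamental square $K$ is the
sum of the planar kernel, which is homogeneous of degree $-2$, and a smooth function
$K_{\rm sm}$.

\begin{lemma}\label{geo}
For $b_0$ small, every configuration has the following properties.
\begin{itemize}
\item[i)] $X_n:=(h_nG_n)^{-1}(x_{n+1}-x_n)$ stays within $1/A_n$ of $X_{*,n}$.
\item[ii)] $\rho^{<n}$ vanishes on $B(x_n,4h_{n-1})$, and $\rho^n,\dots,\rho^N$ are
supported in $B(x_n,5R_nh_n)$.
\item[iii)] In the $n$-th coordinates, and within distance $1$ of $Q_n$, the velocity
$\V\rho$ becomes $A_n\V_{G_n}\theta_n+e_n$. After cutting off $e_n$ outside $Q_n$, the
pair $(G_n,e_n)$ is admissible.
\item[iv)] For $n\ge1$, $|\rho^n|+|\V\rho^n|\lesssim A_nh_n$ and
$|\nabla\rho^n|+|\nabla\V\rho^n|\lesssim A_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume inductively that $\rho^{<n}=0$ on $B(x_n,4h_{n-1})$ and that
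$$
\nabla u_n(x_n)=\nabla v_*(x_*(t))+O\Big(h_1+\sum_{1\le j<n}A_j^{-1}\Big).
$$
This is true for $n=1$. Then $G_n$ is close to $G_*$ in $C^1$, so it satisfies the
conditions of Definition \ref{deflayer}. Each derivative of $u_n$ is $O(\Pi_n)$ on
$B(x_n,3h_{n-1})$, and $\|\rho^n\|_{L^1}\le h_n^3\Pi_n$. In the $n$-th coordinates
$u_{n+1}$ becomes $A_n\V_{G_n}\theta_n+e_n^{\rm out}$, where, with $x=x_n+h_nG_nX$,
\begin{equation}\label{eout}
e_n^{\rm out}=(h_nG_n)^{-1}\big[u_n(x)-u_n(x_n)-\nabla u_n(x_n)(x-x_n)
+K_{\rm sm}*\rho^n(x)\big].
\end{equation}
This field is $O(h_n\Pi_n)$ in $C^4$ for $|X|\le3R_n$. Near $X_{*,n}$ we have $\bt_n=0$.
So by \eqref{res} the field $A_n\V_{G_n}\theta_n+e_n^{\rm out}$ is $O(A_n^C\delta_n)$ in
$C^1$ there. As $X_n$ is one of its trajectories, i) follows, and also
$|\nabla u_{n+1}(x_{n+1})-\nabla u_n(x_n)|\le1/A_n$. The distance from $X_n$ to $Q_n$ is at
least $1/(5b_n)$, and so $\rho^{<n+1}=0$ on $B(x_{n+1},4h_n)$. This closes the induction
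and proves ii).

The layers $j>n$ lie at distance more than $h_n$ from the region considered in iii). They
contribute $O(h_{n+1}^3\Pi_{n+1})$ to $e_n$ in $C^4$. This proves iii). Finally iv) follows
from $\V_G\theta=-c\bt e_s+v_0/A+\V_Gw$.
\end{proof}

\begin{Prop}\label{chain}
For every $N$ there is a configuration whose density $\rho_N$ belongs to $C([0,T];H^3)$ and
solves $\rho_t+\V\rho\cdot\nabla\rho=0$, and in which each $\theta_n$ is a layer with
$\theta_n(t_n^*)=\bt_n$ and $\mu(\theta_n)\le\delta_n^3$. Moreover $\rho^0(0)=\rho_*(0)$.
\end{Prop}

\begin{proof}
The configurations form a closed convex subset of a product of spaces $C([0,T];H^2)$. Given
one of them, compute the pairs $(G_n,e_n)$, and let the new $\theta_n$ be the layer of
Proposition \ref{ref}. Let $e_0$ be $\sum_{n\ge1}\V\rho^n$, smoothly cut off so that it is
unchanged outside $B(x_*,8h_0)$ and vanishes on $B(x_*,4h_0)$. It is $O(h_1^2)$ in $C^4$.
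Let the new $\rho^0$ solve
$$
\rho^0_t+(\V\rho^0+e_0)\cdot\nabla\rho^0=0,\qquad \rho^0(0)=\rho_*(0).
$$
Since $\rho_*$ is smooth, $\|\rho^0-\rho_*\|_3\lesssim h_1^2$, and $\rho^0$ vanishes on
$B(x_*,9h_0)$. So we have a new configuration.

The image of this map is bounded in $H^3$, equi-Lipschitz in time with values in $H^2$, and
has supports in fixed compact sets. Hence it is relatively compact. The quantities $G_n$,
$t_n^*$ and $e_n$ depend continuously on the configuration. By compactness and uniqueness the
map is therefore continuous. Schauder's theorem gives a fixed point, and at a fixed point
every $\rho^n$ is transported by $\V\rho$.
\end{proof}

\section{From finite chains to weak solutions}

Fix $N\ge2$. For $\sigma\in[0,1]$ we modify the datum $\rho_N(0)$ by replacing
$\theta_N(s,y,0)$ with $\theta_N(s-\sigma,y,0)$. Since $\|\partial_s\bt\|_3\le A^CR^{-1/2}$,
the new profile is within $\delta_N^2$ of $\bt_N$ in $H^3$. Let $\rho_N^\sigma$ be the $H^3$
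solution with this datum. Transporting the pieces of the datum by its velocity we obtain
$\tilde\rho^0,\dots,\tilde\rho^N$. Then \eqref{frames} defines $\tilde x_n$, $\tilde G_n$ and
$\tilde\theta_n$.

We call $\sigma$ \emph{good} if $\rho^\sigma_N$ exists on $[0,T]$ and
$(\tilde\rho^0,\tilde\theta_1,\dots,\tilde\theta_N)$ is a configuration. In that case each
$\tilde\theta_n$ is a layer, by Lemma \ref{geo}. We denote by $\tilde\Nc_n$ its number from
Proposition \ref{emit}, and we set
$$
\Nc_n^\sharp=\tilde\Nc_n\quad(n<N),\qquad \Nc_N^\sharp=\tilde\Nc_N+\sigma\int\bt_N\,dX .
$$

\begin{lemma}\label{quiet}
If $\sigma$ is good, then $\Nc_j^\sharp<\delta_j^{5/2}$ for $2\le j\le N$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $j=n+1$. We shall apply Proposition \ref{amp} to
$\theta_n$ and $\tilde\theta_n$, which have the same initial value. We drop the index $n$, and
replace the index $n+1$ by a prime. The symbol $\Delta$ denotes the difference between the
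perturbed and the unperturbed quantity. Let
$$
\nu=A'\Nc^{\sharp\prime}(h'/h)^4,\qquad\text{so that}\qquad
e^{-5/b}=h'^5\le h'^4\delta'^{5/2}\le\nu\le1 .
$$
It suffices to verify \eqref{hyp}. For $t\le t_1$ set
$$
\mathcal G(t)=\sup_{[0,t]}\big(\|\Delta\rho^{<n}\|+|\Delta x_n|+|\Delta G|\big),
\qquad \mathcal H=\mathcal G+\W+\nu .
$$
We have $\mathcal G(0)=0$, and we argue as long as $\mathcal G\le h_{n-1}/2$.

\emph{The outer field.} Both $\rho^{<n}$ and $\tilde\rho^{<n}$ vanish on $B(x_n,3h_{n-1})$. So
each derivative of $\Delta u_n$ is $O(\Pi\|\Delta\rho^{<n}\|)$ on $B(x_n,2h_{n-1})$. By
\eqref{eout},
\begin{equation}\label{dout}
\Delta e^{\rm out}=O(h\Pi\mathcal H)\quad\text{in }C^2(\{|X|\le3R\}).
\end{equation}
Near $X_*$ the field which moves $X_n$ has Lipschitz constant at most $1$. There it is
$O(\Pi)$ in $C^2$, and its variation is $O(\Pi\mathcal H)$ in $C^1$, because $X_*$ is far from
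$Q$. Hence
\begin{equation}\label{dgeo}
|\Delta X_n|+|\Delta x_{n+1}|+|\Delta G'|\lesssim\Pi\mathcal H .
\end{equation}

\emph{The inner field.} The two layers of index $n+1$ have the same $L^2$ norm, and the
unperturbed one has $\Nc'\le\delta'^3$ by \eqref{Nsize}. Also
$\Delta D'(0)=(\Nc^{\sharp\prime}-\tilde\Nc')e_s$. We use \eqref{step} for both layers, with
$b'^{1/2}=A^{-2}$ and $A'^C\delta'^3\le A^{-2}\Nc^{\sharp\prime}$. Together with \eqref{dgeo}
this gives
\begin{equation}\label{dD}
\Delta D'=\Nc^{\sharp\prime}\big(e_s+O(A^{-2}+\one_{t\le A^{-2}})\big)+O(\Pi'\mathcal H).
\end{equation}
The density $\rho^{>n}=\sum_{j>n}\rho^j$ has the same constant mass
$\mathfrak m=O(h'^3\Pi')$ in both solutions. The layers $j\ge n+2$ have $L^1$ norm less than
$h'^5$. By Taylor's formula, for $|x-x_{n+1}|\ge h$ we have, in $C^1$,
\begin{equation}\label{multi}
\V\rho^{>n}(x)=\mathfrak m\,K(x-x_{n+1})-A'h'^4(G'D')\cdot\nabla K(x-x_{n+1})+O(h'^5\Pi').
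\end{equation}
The same holds for the perturbed solution. When we subtract, the remainders and the
variations of the geometry in \eqref{multi} and \eqref{dD} contribute $O(h'^{1/2}\mathcal H)$,
because $h'^5\Pi'\le h'^{1/2}\nu$. This remains true in the $n$-th coordinates and in
$H^1(Q)$. In those coordinates the planar part of the dipole term is
$$
-A'(h'/h)^4\,(G^{-1}G'D')\cdot\nabla K_G(X-X_n),
$$
and $K_{\rm sm}$ contributes $O(h^3\Pi\nu)$ to the difference. Up to $O(t+1/A)$ we may replace
$G,G',X_n$ by their initial values. So, with $d=G_b^{-1}G_{b'}e_s$, \eqref{dout} and
\eqref{dD} yield
\begin{equation}\label{de}
\|\Delta e-\nu\Theta\|_{H^1(Q)}\lesssim h^{1/2}\mathcal H
+\nu\big(A^{-1/2}+\one_{t\le A^{-2}}\big).
\end{equation}

\emph{The feedback.} On the support of $\rho^{<n}$ we have
$|\Delta\V\rho^n|\lesssim h^3\Pi\mathcal H$. By \eqref{multi} and \eqref{dD} the same bound
holds there for $\Delta\V\rho^{>n}$. Moreover
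$$
(\partial_t+\V\rho_N^\sigma\cdot\nabla)\Delta\rho^{<n}
=-\big(\V\Delta\rho^{<n}+\Delta\V\rho^n+\Delta\V\rho^{>n}\big)\cdot\nabla\rho^{<n}.
$$
By Lemma \ref{geo}, $|\nabla\rho^{<n}|+|\nabla u_n|\lesssim A_{n-1}$, and $A_{n-1}t_1\le1$.
The $L^2$ energy estimate gives $\|\Delta\rho^{<n}\|\lesssim h^3\Pi\mathcal H$. Then
\eqref{frames} gives the same bound for $\Delta x_n$ and $\Delta G$. Consequently
$$
\mathcal G\le h^2(\W+\nu).
$$
In particular the condition $\mathcal G\le h_{n-1}/2$ persists up to $t_1$. This bound and
\eqref{de} imply \eqref{hyp}. So $\nu<e^{-5/b}$, a contradiction.
\end{proof}

Only the first layer can therefore be disturbed. We measure its disturbance by
$$
J_N(\sigma)=\sup_{[0,T]}\|\tilde\theta_1-\bt_1\| .
$$

\begin{lemma}\label{shoot}
For every $N\ge2$ and every $\ell\in[\delta_1^3,\delta_1^{3/2}]$ there is a good $\sigma$ with
$J_N(\sigma)=\ell$.
\end{lemma}

\begin{proof}
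The value $\sigma=0$ is good, and $J_N(0)\le\delta_1^3$. For fixed $N$ the good solutions are
bounded in $H^3$. By continuous dependence the set of good $\sigma$ is closed, and $J_N$ is
continuous on it. Let $[0,\sigma_N]$ be its component containing $0$. Since
$\int\bt_N\ge1$, Lemma \ref{quiet} shows that $\sigma_N<1$.

For a good $\sigma$, the conditions on the supports and on $\tilde\rho^0$ hold with room to
spare, by the arguments in Propositions \ref{ref} and \ref{chain}. So the maximality of
$\sigma_N$ forces $\mu(\tilde\theta_n)=\delta_n$ at $\sigma_N$ for some $n$. Then
$\tilde\Nc_n\ge\delta_n^{5/2}$ by \eqref{Nsize}, and Lemma \ref{quiet} gives $n=1$. By Lemma
\ref{HF} and \eqref{weq}, $\delta_1\le A_1^C(\delta_1^2+J_N(\sigma_N))$. Hence
$J_N(\sigma_N)\ge\delta_1^{3/2}$, and we apply the intermediate value theorem.
\end{proof}

\begin{theorem}\label{main}
There is an absolute constant $\kappa$ with the following property. Let
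$\hat\rho\in C^\infty(\Tp^2)$ have mean zero, and let $\varepsilon>0$. Then there are $T>0$ and a
density $\rho_0$ of mean zero, with $\|\rho_0-\hat\rho\|_{LL^\kappa}<\varepsilon$, such that
\eqref{IPM} has a continuum of distinct weak solutions on $[0,T]$ with datum $\rho_0$ and
$$
\rho,\ v\in L^\infty(0,T;LL^\kappa).
$$
Each of these solutions is a uniform limit of $H^3$ solutions, and belongs to
$C^\alpha(\Tp^2\times[0,T])$ for every $\alpha<1$.
\end{theorem}

\begin{proof}
Let $\kappa=4p^2+1$. We first reduce to \eqref{base}. We can make $\hat\rho$ constant on a ball
$B(x_*,\epsilon)$ by a smooth correction of size $O(\epsilon)$ and with gradient $O(1)$. Its
$LL^\kappa$ norm is $O(|\log\epsilon|^{-\kappa})$. Adding, if necessary, a small smooth bump
outside this ball, we make $\partial_2v_1(x_*)\ne0$. We then subtract a constant and use the
symmetries $x_1\mapsto-x_1$ and $\rho\mapsto\lambda\rho(x,\lambda t)$, $\lambda>0$. This gives
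\eqref{base}.

Since $A_n=|\log h_n|^{4p^2}$, Lemma \ref{geo} iv) gives, in every configuration,
$$
\|\rho^n\|_{LL^\kappa}+\|\V\rho^n\|_{LL^\kappa}\lesssim|\log h_n|^{-1}=b_{n-1}\qquad(n\ge1).
$$
So the good solutions $\rho_N^\sigma$ and their velocities are bounded in $LL^\kappa$, uniformly
in $N$, $\sigma$ and $t$. As the velocities are bounded, the densities have the same type of
modulus of continuity in time. Also $\|\rho_N(0)-\rho_*(0)\|_{LL^\kappa}\lesssim b_0$, which is as
small as we wish.

Fix a subsequence along which $\rho_N(0)$ converges uniformly, to $\rho_0$. The difference
$\rho_N^\sigma(0)-\rho_N(0)$ is $O(A_Nh_N)$ uniformly, and this tends to zero. For
$\ell\in[\delta_1^3,\delta_1^{3/2}]$ choose $\sigma=\sigma(N,\ell)$ by Lemma \ref{shoot}. Along a
further subsequence $\rho_N^\sigma$ converges uniformly to some $\rho_\ell$, and the velocities
converge in $C([0,T];L^2)$. Thus $\rho_\ell$ is a weak solution with datum $\rho_0$, and it has the
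stated regularity.

We may also assume that $\tilde\rho^0$ and $\tilde\theta_1$ converge in $C([0,T];H^2)$. Their
limits can be read off from $\rho_\ell$. The first is the restriction of $\rho_\ell$ to the
complement of $B(x_*,8h_0)$. It determines $x_1$ and $G_1$ by \eqref{frames}. The second is the
restriction of $(A_1h_1)^{-1}\rho_\ell(x_1+h_1G_1X)$ to $Q_1$. Hence
$\ell=\sup_t\|\theta_1-\bt_1\|$ is determined by $\rho_\ell$, and the solutions are distinct.
Finally we subtract their common mean and undo the symmetries.
\end{proof}

\begin{remark}
As uniform limits of classical solutions, our solutions conserve $\int f(\rho)\,dx$ for every
continuous $f$. So no admissibility condition based on these quantities can select one of them.
For the same reason the datum cannot be zero, as it is in \cite{CFG}. By scaling, non-uniqueness
occurs on any prescribed interval $[0,T]$. Extending the solutions as constant in a second
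horizontal variable gives non-uniqueness in the same class on $\Tp^3$.
\end{remark}

We end by showing that the theorem is false for $\kappa=1$. The statement is of the same nature as
the results of \cite{AB,IKKL}, and we include the short proof for completeness.

\begin{Prop}\label{uniq}
There is at most one weak solution with a given datum such that $\rho,v\in L^\infty(0,T;LL^1)$.
\end{Prop}

\begin{proof}
A log-Lipschitz, divergence free velocity has a unique flow, which preserves measure and
transports the density \cite{BC}. Let $\mathcal X,\tilde{\mathcal X}$ be the flows of two
solutions, lifted to $\R^2$, and let $z=\tilde{\mathcal X}-\mathcal X$. Both solutions carry the
same density along their trajectories. So Darcy's law gives
$z_t=\nabla P(\mathcal X)-\nabla\tilde P(\tilde{\mathcal X})$. We have
$\int P(\tilde{\mathcal X})=\int P(\mathcal X)$ and $\nabla P\in LL^1$. Taylor's formula then yields
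$$
\Big|\int\nabla P(\mathcal X)\cdot z\Big|\lesssim\int|z|^2\log(e+|z|^{-1}),
$$
and similarly for $\tilde P$. By Jensen's inequality $I=\int|z|^2$ satisfies
$\dot I\lesssim I\log(e+1/I)$. Since $I(0)=0$, Osgood's lemma gives $I=0$.
\end{proof}

\begin{remark}
Our $\kappa$ is large, mainly because each layer has to act much faster than the one which receives
its signal. We do not know whether Theorem \ref{main} holds for every $\kappa>1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} J. Azzam and J. Bedrossian, Bounded mean oscillation and the uniqueness of active
scalar equations, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \'Equations de transport relatives \`a des champs de
vecteurs non-lipschitziens et m\'ecanique des fluides, \emph{Arch. Ration. Mech. Anal.} 127 (1994).

\bibitem{Choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with
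unbounded vorticity, arXiv:2610.37653.

\bibitem{CFG} D. C\'ordoba, D. Faraco and F. Gancedo, Lack of uniqueness for weak solutions of the
incompressible porous media equation, \emph{Arch. Ration. Mech. Anal.} 200 (2011); arXiv:0912.3210.

\bibitem{CGO} D. C\'ordoba, F. Gancedo and R. Orive, Analytical behavior of two-dimensional
incompressible flow in porous media, \emph{J. Math. Phys.} 48 (2007).

\bibitem{CGZ} D. C\'ordoba, J. G\'omez-Serrano and A. Zlato\v s, A note on stability shifting for
the Muskat problem, arXiv:1501.02694.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, Finite time singularities of smooth solutions
for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.

\bibitem{Dai} M. Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.

\bibitem{Gill} A. E. Gill, A proof that convection in a porous vertical slab is stable,
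\emph{J. Fluid Mech.} 35 (1969).

\bibitem{GR} V. Giri and R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration,
\emph{Invent. Math.} 238 (2024).

\bibitem{GS} Y. Guo and W. Strauss, Instability of periodic BGK equilibria,
\emph{Comm. Pure Appl. Math.} 48 (1995).

\bibitem{HK} I. Herbst and T. L. Kriete, The Howland--Kato commutator problem, arXiv:1804.05227.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III},
Springer, 1985.

\bibitem{H1} T. Y. Hou, X. Qin, P. Song and W. Zhang, Nonuniqueness of the 2D Euler evolutions with
$L^1\cap L^p$ vorticity, arXiv:2610.40553.

\bibitem{H2} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique
Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem{IKKL} H. In, D. Kim, J. Kim and S. Lee, A Lagrangian approach to uniqueness for active
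scalars in generalized mean oscillation spaces, arXiv:2611.07834.

\bibitem{IV} P. Isett and V. Vicol, H\"older continuous solutions of active scalar equations,
\emph{Ann. PDE} 1 (2015).

\bibitem{Kato} T. Kato, Positive commutators $i[f(P),g(Q)]$, \emph{J. Funct. Anal.} 96 (1991).

\bibitem{Pal} S. Palasek, Non-uniqueness in the Leray--Hopf class for a dyadic Navier--Stokes model,
\emph{Int. Math. Res. Not.} (2025).

\bibitem{Shv} R. Shvydkoy, Convex integration for a class of active scalar equations,
\emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{Sz} L. Sz\'ekelyhidi Jr., Relaxation of the incompressible porous media equation,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).

\bibitem{Zhao} X. Zhao, An Onsager-type theorem for general 2D active scalar equations,
arXiv:2412.11094.

\bibitem{Zheng} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without
forcing, arXiv:2610.06544.

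\end{thebibliography}

\end{document}
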